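\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\topic}[1]{\medskip\textit{#1}}

\begin{document}

\title[Quantum cluster integrable systems]{Constructing and counting joint eigenfunctions of quantum cluster integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every convex lattice polygon with $g$ interior points, Goncharov and Kenyon attached $g$ commuting elements of a quantum torus. These act as finite difference operators on $L^2(\R^g)$. The quantization conditions conjectured by Franco, Hatsuda, and Mari\~no presuppose that these operators have a discrete joint spectrum for every $\hbar>0$. We prove that they do, for all polygons and all $\hbar>0$: their Friedrichs extensions commute strongly and admit an orthonormal basis of joint eigenfunctions that is real analytic in $\hbar$. We also count the joint eigenvalues, with a separate bound on each Hamiltonian, and identify the leading term as the volume of a tropical polytope. The main tool is a general theorem: the resolvent of any positive combination of exponentials of position and momentum is real analytic in $\hbar$.
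\end{abstract}

\maketitle
\thispagestyle{empty}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a minimal bipartite graph on a torus, with positive edge weights, whose Newton polygon has $g\geq1$ interior lattice points. In \cite{GK13}, Goncharov and Kenyon proved that the dimer partition function of $\Gamma$ defines an integrable system with $g$ degrees of freedom, and that its Hamiltonians $H_1,\dots,H_g$ lift to commuting elements of a quantum torus. These \textit{cluster integrable systems} include the periodic relativistic Toda chains of Ruijsenaars; see \cite{Rui90,EFS12}. Exact quantization conditions for their joint spectra were conjectured by Hatsuda and Mari\~no \cite{HM16} for the Toda chains, and by Franco, Hatsuda, and Mari\~no \cite{FHM16} in general.

These conjectures rest on an analytic problem. For $\hbar>0$ the quantum Hamiltonians are unbounded finite difference operators on $L^2(\R^g)$, and unbounded operators that commute algebraically need not have a joint spectrum; see \cite{Nel59}. One needs self-adjoint extensions that \textit{commute strongly}, meaning that their spectral projections commute, and one needs their joint spectrum to be discrete. We solve this problem for every polygon and every $\hbar>0$.

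\begin{theorem}\label{thm:main}
Realize the quantum Hamiltonians of $\Gamma$ on $L^2(\R^g)$ by their Friedrichs extensions.
\begin{enumerate}
\item For every $\hbar>0$ these operators commute strongly, and each of them has a trace class inverse.
\item They admit an orthonormal basis $(f_j)_{j\geq1}$ of joint eigenfunctions such that each $f_j$ and its eigenvalues $E_{1,j},\dots,E_{g,j}$ are real analytic functions of $\hbar\in(0,\infty)$.
\item For every $\hbar>0$ and $\mathbf t=(t_1,\dots,t_g)\in(\R_{>0})^g$ there is a constant $c(\Gamma,\hbar,\mathbf t)>0$ such that, as $L\to\infty$,
\[
\#\{j \mid E_{i,j}\leq e^{t_iL},\ \forall i=1,\dots,g\}=c(\Gamma,\hbar,\mathbf t)\cdot L^{2g}+O(L^{2g-1}).
\]
\end{enumerate}
\end{theorem}

The constant $c(\Gamma,\hbar,\mathbf t)$ is computed in Theorem \ref{thm:weyl}. The Friedrichs extensions are canonical in two ways. They are the only self-adjoint extensions that depend analytically on $\hbar$, see Remark \ref{rem:unique}, and they are compatible with cluster mutations, see Theorem \ref{thm:mutation}.

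The closest earlier results concern one degree of freedom, where commutativity is not an issue. Kashaev and Mari\~no \cite{KM16} proved the trace class property for a large family of quantized mirror curves. Laptev, Schimmer, and Takhtajan \cite{LST16} obtained the leading eigenvalue asymptotics for two families of such curves. With several degrees of freedom, the Toda chains have been studied through explicit integral formulas: see \cite{KLS02,SS18} for the open chain, whose spectrum is continuous, and \cite{KLS02,BKP18} for separation of variables and Baxter operators for the periodic chain. We know of no earlier proof of strong commutativity for general polygons. Our proof uses no formulas for eigenfunctions and applies to every commuting family with positive coefficients.

\topic{Setting.} We fix a real symplectic vector space $(V,\omega)$ of dimension $2n\geq2$. The dual $V^*$ carries the Liouville measure $\vol$, which is Lebesgue measure in the coordinates given by any symplectic basis of $V$. Let $Z(v)$, $v\in V$, be the self-adjoint generators of the Schr\"odinger representation on $L^2(\R^n)$, normalized by $[Z(v),Z(w)]=i\omega(v,w)$. We always write $b=\sqrt\hbar$.

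\topic{Notation.} A \textit{positive polynomial} is a function on $V^*$ of the form
\[
A=\sum_{v\in S}c_ve^v,
\]
where $S\subseteq V$ is finite and non-empty and every $c_v$ is positive. We call $A$ \textit{proper} if $0$ lies in the interior of the convex hull of $S$. The \textit{tropicalization} of $A$ is
\[
A^{\mathrm{trop}}(\xi):=\max_{v\in S}\xi(v),\qquad \xi\in V^*.
\]
Let $\cD\subseteq L^2(\R^n)$ be the span of the Gaussians $e^{-|x|^2/2+\zeta\cdot x}$, $\zeta\in\C^n$. On $\cD$ we have the positive symmetric operator
\[
A^0_\hbar:=\sum_{v\in S}c_ve^{bZ(v)},
\]
whose Friedrichs extension we denote by $A_\hbar$. Two positive polynomials $A=\sum c_ve^v$ and $B=\sum d_we^w$ \textit{commute formally} if
\begin{equation}\label{eq:formal}
\sum_{v+w=u}c_vd_w\sin\big(\hbar\,\omega(v,w)/2\big)=0,\qquad\forall u\in V,\ \forall\hbar>0.
\end{equation}
This says that their Weyl ordered lifts commute in the quantum torus with generic parameter.

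\topic{Strong commutativity.} The first part of Theorem \ref{thm:main} comes from the following general principle.

\begin{theorem}\label{thm:commute}
If two positive polynomials $A$ and $B$ commute formally, then $A_\hbar$ and $B_\hbar$ commute strongly for every $\hbar>0$.
\end{theorem}

\begin{remark}
It is not enough to assume \eqref{eq:formal} at the given value of $\hbar$. If $\hbar\,\omega(v,w)=2\pi$, then $e^{bZ(v)}$ and $e^{bZ(w)}$ commute on $\cD$ but do not commute strongly. This example goes back to Fuglede; see \cite{Fug82}.
\end{remark}

\topic{Dependence on the Planck constant.} We deduce Theorem \ref{thm:commute} from the next result.

\begin{theorem}\label{thm:analytic}
Let $A$ be a positive polynomial.
\begin{enumerate}
\item The map $\hbar\mapsto(1+A_\hbar)^{-1}$ is real analytic on $(0,\infty)$ in the operator norm.
\item If $A$ is proper, then $A_\hbar^{-1}$ is of trace class and is real analytic on $(0,\infty)$ in the trace norm.
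\item For all sufficiently small $\hbar>0$, the operator $A^0_\hbar$ is essentially self-adjoint on $\cD$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:unique}
By (1), (3), and the identity theorem, $(A_\hbar)_{\hbar>0}$ is the only family of self-adjoint extensions of the operators $A^0_\hbar$ whose resolvent at $i$ is real analytic in $\hbar$.
\end{remark}

\topic{Main ideas of the proof of Theorem \ref{thm:commute}.} In Fock space, $A_\hbar$ is a Toeplitz operator whose symbol is comparable to $e^{bh}$, where $h$ is the tropicalization of $A$. Analytic dependence on the symbol is classical when the symbol changes by bounded factors; compare \cite{PW90}. Here the factors are unbounded, and even the form domain moves with $b$. However, $h$ is Lipschitz and the Fock projection has a Gaussian kernel. Conjugating the projection by $e^{bh/2}$ therefore gives a bounded operator that is entire in $b$. This lets us express the resolvent through the inverse of a bounded, coercive, holomorphic family.

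The same expression, combined with the exponential weight method of Combes and Thomas \cite{CT73}, shows that the resolvent preserves a rate of decay that stays fixed as $b\to0$. For small $b$ this decay is enough to turn formal commutation into commutation of resolvents. Analytic continuation then covers all $b>0$.

\topic{Joint spectra.} Let $A_1,\dots,A_r$ be positive polynomials that commute formally in pairs and whose sum is proper.

\begin{theorem}\label{thm:basis}
The operators $(A_i)_\hbar$ admit an orthonormal basis $(f_j)_{j\geq1}$ of joint eigenvectors such that each $f_j$ and its eigenvalues $E_{1,j},\dots,E_{r,j}$ are real analytic in $\hbar\in(0,\infty)$.
\end{theorem}

\topic{Asymptotics of joint spectra.} For $\mathbf t\in(\R_{>0})^r$ consider the polytope
\[
\Delta_{\mathbf t}:=\{\xi\in V^*\mid A_i^{\mathrm{trop}}(\xi)\leq t_i,\ \forall i=1,\dots,r\}.
\]
It is a neighborhood of the origin, and it is bounded because $\sum_iA_i$ is proper.

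\begin{theorem}\label{thm:weyl}
For every $\hbar>0$ and $\mathbf t\in(\R_{>0})^r$, as $L\to\infty$,
\[
\#\{j\mid E_{i,j}\leq e^{t_iL},\ \forall i=1,\dots,r\}=\frac{\vol(\Delta_{\mathbf t})}{(2\pi\hbar)^n}\cdot L^{2n}+O(L^{2n-1}).
\]
\end{theorem}

As in \cite{LST16}, the proof averages over coherent states using the inequalities of Berezin and Lieb \cite{Ber72,Lie73}.

\topic{Quantized mirror curves.} For $n=r=1$ our operators are the quantized mirror curves of Grassi, Hatsuda, and Mari\~no \cite{GHM16}, with arbitrary Newton polygon and positive coefficients. Theorems \ref{thm:analytic} and \ref{thm:weyl} give the following.

\begin{corollary}
Let $n=1$ and let $A$ be a proper positive polynomial. The spectral determinant $\det(1+\kappa A_\hbar^{-1})$ is entire in $\kappa$ and real analytic in $\hbar>0$. The number of eigenvalues of $A_\hbar$ that are at most $e^L$ equals
\[
\frac{\vol\{A^{\mathrm{trop}}\leq1\}}{2\pi\hbar}\cdot L^2+O(L).
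\]
\end{corollary}

\topic{Mutations.} Given $u\in V$ and $\kappa>0$, the \textit{mutation} $\mu_{u,\kappa}$ is the substitution
\[
e^v\mapsto e^v(1+\kappa e^u)^{\omega(u,v)}.
\]
Following Fock and Goncharov \cite{FG09}, it is quantized by the unitary operator $U:=\Psi(bZ(u)+\log\kappa)$, where $\Psi$ is the quantum dilogarithm recalled in \S2.

\begin{theorem}\label{thm:mutation}
Suppose that $A$ and $A':=\mu_{u,\kappa}(A)$ are positive polynomials and that $\omega(u,v)\in\{-1,0,1\}$ for every exponent $v$ of $A$. Then $A'_\hbar=U^{-1}A_\hbar U$ for every $\hbar>0$. In particular, the joint spectrum in Theorem \ref{thm:main} is invariant under spider moves of the weighted graph $\Gamma$.
\end{theorem}

\begin{remark}
We construct the spectrum that the conjectures of \cite{HM16,FHM16} describe. We do not prove the quantization conditions themselves, nor their symmetry under $\hbar\mapsto4\pi^2/\hbar$.
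\end{remark}

\topic{Organization of the paper.} Section 2 collects facts about Fock space, perturbation theory, dimers, and the quantum dilogarithm. Theorems \ref{thm:commute} and \ref{thm:analytic} are proved in \S3, and Theorems \ref{thm:basis} and \ref{thm:weyl} in \S4. The applications to dimers, Theorems \ref{thm:main} and \ref{thm:mutation}, occupy \S5.

\section{Background material}

\topic{Fock space.} Identify $V$ with $\C^n$ so that $\omega(v,w)=2\operatorname{Im}(v\cdot\bar w)$, and put $\ell_v(z):=2\operatorname{Re}(z\cdot\bar v)$. The map $\C^n\to V^*$ that sends $z$ to the functional $v\mapsto b\ell_v(z)$ carries the measure $\pi^{-n}dz$ to $(2\pi\hbar)^{-n}\vol$.

Let $d\gamma:=\pi^{-n}e^{-|z|^2}dz$ and $\cH:=L^2(\C^n,\gamma)$. The \textit{Fock space} $\cF\subseteq\cH$ is the closed subspace of entire functions. The orthogonal projection onto $\cF$ is
\[
PF(z)=\int e^{z\cdot\bar w}F(w)\,d\gamma(w).
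\]
This integral converges and defines an entire function whenever $e^{-C|z|}F\in\cH$ for some $C$. If such an $F$ is itself entire, then $PF=F$.

For $s\in\C$ and $v\in V$ define an operator on the space of all entire functions by
\[
T_s(v)f(z):=e^{s^2|v|^2/2+sz\cdot\bar v}f(z+sv).
\]
The Bargmann transform identifies $L^2(\R^n)$ with $\cF$, the space $\cD$ with the span of the reproducing kernels $z\mapsto e^{z\cdot\bar w}$, and $e^{itZ(v)}$ with $T_{it}(v)$ for $t\in\R$; see \cite[\S1.6]{Fol89}. On $\cD$ we have $e^{bZ(v)}=T_b(v)$. From now on we work in $\cF$, and we let
\[
A^0_\hbar=\sum_vc_vT_b(v)
\]
act on all entire functions. A direct computation gives
\[
T_b(v)T_b(w)=e^{i\hbar\omega(v,w)/2}\,T_b(v+w).
\]
Hence, if $A$ and $B$ commute formally,
\begin{equation}\label{eq:entire}
A^0_\hbar B^0_\hbar f=B^0_\hbar A^0_\hbar f\qquad\text{for every entire function } f.
\end{equation}

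\topic{Symbols and quadratic forms.} For $f\in\cF$, the reproducing formula applied to $e^{sw\cdot\bar v}f(w)$ at the point $z+sv$ gives
\begin{equation}\label{eq:monomial}
P(e^{s\ell_v}f)=e^{s^2|v|^2/2}\,T_s(v)f.
\end{equation}
Consequently
\begin{equation}\label{eq:toeplitz}
A^0_\hbar f=P(\sigma_bf),\qquad\text{where}\quad\sigma_b:=\sum_vc_ve^{-b^2|v|^2/2}e^{b\ell_v}.
\end{equation}

\begin{lemma}\label{lem:form}
For every $f\in\cF$ the following equality holds in $[0,\infty]$:
\[
q_A(f):=\sum_vc_v\|e^{bZ(v)/2}f\|^2=\int\sigma_b|f|^2\,d\gamma.
\]
\end{lemma}

\begin{proof}
Assume $\|f\|=1$. By \eqref{eq:monomial},
\[
\int e^{it\ell_v}|f|^2\,d\gamma=e^{-t^2|v|^2/2}\langle e^{itZ(v)}f,f\rangle,\qquad t\in\R.
\]
So the law of $\ell_v$ under $|f|^2d\gamma$ is the spectral measure of $Z(v)$ at $f$, convolved with a centered Gaussian of variance $|v|^2$. Take exponential moments and sum over $v$.
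\end{proof}

\topic{Weighted Fock spaces.} For a Lipschitz function $k\colon\C^n\to\C$ put
\[
P_k:=e^kPe^{-k},\qquad\cF_k:=\{f\text{ entire}\mid e^kf\in\cH\},
\]
and give $\cF_k$ the norm $\|e^kf\|$. The next two lemmas are standard, and we include their proofs.

\begin{lemma}\label{lem:proj}
The operator $P_k$ is a bounded idempotent on $\cH$ with range $e^k\cF_k$. If $k$ is real, then $P_k^*=P_{-k}$. The map $s\mapsto P_{sk}$ is entire in the operator norm. If $\Lip(k),\Lip(k')\leq R$, then
\[
\|P_k-P_{k'}\|\leq C_R\Lip(k-k').
\]
\end{lemma}

\begin{proof}
Multiplication by $e^{-|z|^2/2}$ identifies $\cH$ with $L^2(\pi^{-n}dz)$. There the kernel of $P$ has modulus $e^{-|z-w|^2/2}$, and the kernel of $P_k$ is the kernel of $P$ times $e^{k(z)-k(w)}$. Schur's test gives boundedness, the last estimate, and norm convergence of the power series of $P_{sk}$. The formula for the adjoint is visible on the kernel. The range of $P_k$ lies in $e^k\cF_k$, and $P_k$ fixes this space pointwise by the reproducing formula.
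\end{proof}

\begin{lemma}\label{lem:core}
Let $k$ be real and Lipschitz, and let $m$ be a measurable function bounded above and below by positive constants. Then $\cF_k$ is a Hilbert space for the inner product $(f,\varphi):=\int me^{2k}f\bar\varphi\,d\gamma$, the subspace $\cD$ is dense in it, and
\begin{equation}\label{eq:pairing}
(f,\varphi)=\int P(me^{2k}f)\,\bar\varphi\,d\gamma,\qquad\forall f,\varphi\in\cF_k.
\end{equation}
\end{lemma}

\begin{proof}
Completeness holds because the range of $P_k$ is closed. Since $P_k$ fixes $e^k\varphi$,
\[
(f,\varphi)=\langle me^kf,P_ke^k\varphi\rangle=\langle P_{-k}(me^kf),e^k\varphi\rangle,
\]
which is \eqref{eq:pairing}. If $(f,\varphi)=0$ for every reproducing kernel $\varphi$, then $P(me^{2k}f)=0$. By \eqref{eq:pairing} this forces $(f,f)=0$.
\end{proof}

\topic{Rellich's theorem.} We use the following facts from \cite[II.6, VII.1, VII.3]{Kat76}. Let $R(b)$ be a real analytic family of bounded self-adjoint operators. An isolated eigenvalue of $R(b_0)$ of finite multiplicity splits, for $b$ near $b_0$, into finitely many real analytic branches with real analytic eigenprojections. A real analytic family of orthogonal projections of finite rank over an interval has a real analytic orthonormal frame. A real analytic family of Hermitian matrices over an interval has a real analytic orthonormal eigenbasis.

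\topic{Dimers on a torus.} Let $\Gamma$ be a bipartite graph on a torus $\mathbf T$, with no vertices of valence one and with all faces discs. A \textit{zig-zag path} turns maximally left at the vertices of one color and maximally right at those of the other. The graph is \textit{minimal} if, in the universal cover, no zig-zag path is closed or crosses itself, and no two of them cross twice in the same order.

Orient the edges from black to white, so that each perfect matching $M$ is a $1$-chain. Reversing the cyclic order at the vertices of one color turns $\Gamma$ into a new ribbon graph. Its intersection form is an alternating form $\omega$ on $H_1(\Gamma;\R)$. Goncharov and Kenyon also construct a real $1$-chain $\theta=\sum_e\theta_ee$. They place the zig-zag paths on $\R/\Z$ according to their directions, and let $\theta_e$ be the angle between the two paths through $e$. We need the following facts; see \cite[\S\S2--4]{GK13}, and also \cite[Chapter 4]{Bro12} for the matchings in the last sentence of (D2).
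\begin{enumerate}
\item[(D1)] The kernel of $\omega$ is spanned by the zig-zag cycles, and their classes span $H_1(\mathbf T;\R)$. The quotient $V:=H_1(\Gamma;\R)/\ker\omega$ has dimension $2g$.
\item[(D2)] The numbers $\theta_e$ are positive and add up to $1$ at each vertex. Thus $M-\theta$ is a cycle. The classes $[M-\theta]\in H_1(\mathbf T;\R)$ lie in one translate of $H_1(\mathbf T;\Z)$, whose elements we call \textit{lattice points}. Their convex hull is the Newton polygon $N$. If $[M-\theta]\in\partial N$, then $M-\theta\in\ker\omega$.
\item[(D3)] Given matchings $M_1,M_2$, let $\widetilde M_1,\widetilde M_2$ be obtained by exchanging their edges along all contractible loops of $M_1-M_2$. Then
\[
\omega(\widetilde M_1-\theta,\widetilde M_2-\theta)=-\omega(M_1-\theta,M_2-\theta).
\]
\end{enumerate}
Let $v_M\in V$ be the image of $M-\theta$. Given edge weights $w_e>0$, the Hamiltonian attached to an interior lattice point $a$ of $N$ is
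\[
H_a:=\sum_{[M-\theta]=a}\Big(\prod_{e\in M}w_e\Big)\,e^{v_M}.
\]
The weights fix the values of the Casimirs. The quantum Hamiltonians of Theorem \ref{thm:main} are the $g$ operators $(H_a)_\hbar$. The last fact concerns the spider move, also called urban renewal, and is needed only for Theorem \ref{thm:mutation}.
\begin{enumerate}
\item[(D4)] Let $\Gamma'$ be obtained from $\Gamma$ by a spider move at a quadrilateral face $Q$, with the corresponding change of weights. Let $u\in V$ be the class of $\partial Q$, suitably oriented. There are a number $\kappa>0$ and an identification of the two symplectic spaces such that $H'_a=\mu_{u,\kappa}(H_a)$ for all $a$. Moreover, $\omega(u,v_M)=\pm(|M\cap\partial Q|-1)$.
\end{enumerate}
The last formula holds because pairing a cycle with $\partial Q$ gives, up to sign, the sum of its coefficients around $Q$, and the $\theta_e$ add up to $1$ around a quadrilateral.

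\topic{The quantum dilogarithm.} After a rescaling of the variable, Faddeev's quantum dilogarithm is a meromorphic function $\Psi$ with the following properties; see \cite{FKV01}. It has modulus one on $\R$, has no zeros or poles in the strip $|\operatorname{Im}t|<\pi+\hbar/2$, and satisfies
\[
\Psi(t-i\hbar/2)=(1+e^t)\,\Psi(t+i\hbar/2).
\]
Uniformly for $|\operatorname{Im}t|\leq\hbar/2$, we have $\Psi(t)\to1$ as $\operatorname{Re}t\to-\infty$, and $\Psi(t)e^{-it^2/2\hbar}$ tends to a non-zero constant as $\operatorname{Re}t\to+\infty$. It follows that, for $s\in\R$ and $0\leq\eta\leq\hbar/2$,
\begin{equation}\label{eq:dilog}
|\Psi(s-i\eta)|\asymp\max\{1,e^{s\eta/\hbar}\},\qquad|\Psi(s-i\hbar/2)|^2=1+e^s.
\end{equation}

\section{Analyticity and strong commutativity}

\topic{Setting.} In Propositions \ref{prop:domain}--\ref{prop:decay}, $A=\sum_{v\in S}c_ve^v$ is a positive polynomial such that the convex hull of $S$ contains $0$. This covers proper polynomials and polynomials of the form $1+B$ with $B$ positive. The function
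\[
h:=\max_{v\in S}\ell_v
\]
is then non-negative and Lipschitz. For $\operatorname{Re}b>0$ put
\[
m_b:=e^{-bh}\sigma_b=\sum_{v\in S}c_ve^{-b^2|v|^2/2}e^{-b(h-\ell_v)}.
\]
For any measurable $\rho\geq0$, the map $b\mapsto e^{-b\rho}$ is holomorphic from $\{\operatorname{Re}b>0\}$ to $L^\infty$, because $\rho^je^{-\epsilon\rho}\leq j!\,\epsilon^{-j}$. Hence $m_b$ and $e^{-bh/2}$ are holomorphic families of bounded multiplication operators. At every point one of the functions $h-\ell_v$ vanishes. So, for real $b>0$,
\begin{equation}\label{eq:lower}
m_b\geq\nu_b:=\min_{v\in S}c_ve^{-b^2|v|^2/2}>0.
\end{equation}

\topic{The Friedrichs extension.} We begin by describing the domain of $A_\hbar$.

\begin{proposition}\label{prop:domain}
The closed form of $A_\hbar$ is $q_A$, with domain
\[
\{f\in\cF\mid q_A(f)<\infty\}=\cF_{bh/2},
\]
and $A_\hbar\geq\nu_b$. For $\varphi\in\cF$, the function $A_\hbar^{-1}\varphi$ is the unique $f\in\cF_{bh/2}$ such that $A^0_\hbar f=\varphi$.
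\end{proposition}

\begin{proof}
Apply Lemmas \ref{lem:form} and \ref{lem:core} with $k=bh/2$ and $m=m_b$. They show that $q_A$ is closed on $\cF_{bh/2}\subseteq\cF$ and has $\cD$ as a core. It is therefore the form of the Friedrichs extension. The lower bound follows from \eqref{eq:lower} and $h\geq0$. By \eqref{eq:toeplitz} and \eqref{eq:pairing},
\[
q_A(f,\psi)=\int(A^0_\hbar f)\,\bar\psi\,d\gamma,\qquad\forall f,\psi\in\cF_{bh/2}.
\]
Thus $A^0_\hbar f=\varphi$ implies $A_\hbar f=\varphi$. The converse follows by taking for $\psi$ the reproducing kernels.
\end{proof}

\topic{A formula for the inverse.} For $\operatorname{Re}b>0$ define a bounded operator on $\cH$ by
\begin{equation}\label{eq:D}
D(b):=P_{-bh/2}\,m_b\,P_{bh/2}+(1-P_{-bh/2})(1-P_{bh/2}).
\end{equation}
By Lemma \ref{lem:proj}, it is holomorphic in $b$.

\begin{proposition}\label{prop:formula}
For real $b>0$ the operator $D(b)$ is self-adjoint and satisfies $D(b)\geq\frac12\min\{1,\nu_b\}$. Moreover,
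\begin{equation}\label{eq:formula}
A_\hbar^{-1}\varphi=e^{-bh/2}D(b)^{-1}e^{-bh/2}\varphi,\qquad\forall\varphi\in\cF.
\end{equation}
\end{proposition}

\begin{proof}
Write $\Pi:=P_{bh/2}$, so that $P_{-bh/2}=\Pi^*$. For $F\in\cH$,
\[
\langle D(b)F,F\rangle=\langle m_b\Pi F,\Pi F\rangle+\|(1-\Pi)F\|^2\geq\tfrac12\min\{1,\nu_b\}\|F\|^2.
\]
This proves the first assertion.

Let $G:=e^{-bh/2}\varphi$ and $F:=D(b)^{-1}G$. Since $\varphi$ is entire, $\Pi^*G=G$. Applying the idempotent $1-\Pi^*$ to the equation $D(b)F=G$ gives
\[
(1-\Pi)^*(1-\Pi)F=0.
\]
Hence $\Pi F=F$, and the equation becomes $\Pi^*m_bF=G$. The first of these identities says that $f:=e^{-bh/2}F$ lies in $\cF_{bh/2}$. The second says that $P(\sigma_bf)=\varphi$. By \eqref{eq:toeplitz} and Proposition \ref{prop:domain}, $f=A_\hbar^{-1}\varphi$.
\end{proof}

\topic{Decay of solutions.} The next statement is useful because $\delta_0$ does not depend on $b$.

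\begin{proposition}\label{prop:decay}
There is a number $\delta_0=\delta_0(A)>0$ such that the following holds for all $0<\delta\leq\delta_0$ and $0<b\leq1$.
\begin{enumerate}
\item The operator $A_\hbar^{-1}$ maps $\cF_{\delta|z|}$ into itself.
\item If $b\Lip(h)\leq\delta/2$, then $A^0_\hbar$ is bounded from $\cF_{\delta|z|}$ to $\cF_{\delta|z|/2}$, and $\cF_{\delta|z|/2}\subseteq\cF_{bh/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k:=\delta|z|$ with $\delta\leq1$. Define $D_k(b)$ by \eqref{eq:D}, with $P_{k\pm bh/2}$ in place of $P_{\pm bh/2}$. Then
\[
D(b)\,e^{-k}=e^{-k}D_k(b).
\]
Lemma \ref{lem:proj} gives $\|D_k(b)-D(b)\|\leq C\delta$, and Proposition \ref{prop:formula} gives $\|D(b)^{-1}\|\leq C$. Here $C$ is independent of $\delta$ and of $b\in(0,1]$. So $D_k(b)$ is invertible once $C^2\delta<1$, and then $D(b)^{-1}e^{-k}=e^{-k}D_k(b)^{-1}$. Thus all three factors in \eqref{eq:formula} preserve $e^{-k}\cH$, which proves (1).

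Under the hypothesis of (2) we have $bh\leq k/2$. This gives the inclusion, and also the bound $\sigma_b\leq Ce^{k/2}$. Boundedness now follows from the identity $e^{k/2}A^0_\hbar f=P_{k/2}(e^{k/2}\sigma_bf)$.
\end{proof}

\topic{Analytic continuation.} We now prove the two general theorems.

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
For a polynomial as in the setting above, \eqref{eq:formula} can be written as
\[
A_\hbar^{-1}=(Pe^{-bh/2})\,D(b)^{-1}\,(e^{-bh/2}P)\big|_{\cF}.
\]
The holomorphic family $D(b)$ is invertible on $(0,\infty)$, and hence on a complex neighborhood of this ray. The right hand side is holomorphic on that neighborhood. Applying this to $1+A$ proves (1).

If $A$ is proper, then $h\geq c|z|$ for some $c>0$. For $\epsilon>0$ the square of the Hilbert--Schmidt norm of $e^{-\epsilon h/2}P$ is
\[
\pi^{-n}\int e^{-\epsilon h}\,dz<\infty.
\]
Writing $e^{-bh/2}P=e^{-(b-\epsilon)h/2}\cdot e^{-\epsilon h/2}P$ with $\epsilon<\operatorname{Re}b$ shows that $e^{-bh/2}P$ is holomorphic in the Hilbert--Schmidt norm. The same holds for $Pe^{-bh/2}$. This proves (2).

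For (3) we may replace $A$ by $1+A$. Take $\delta=\delta_0$, and take $b$ so small that both parts of Proposition \ref{prop:decay} apply. By Lemma \ref{lem:core}, $\cD$ is dense in $\cF_{\delta|z|}$. By Proposition \ref{prop:decay}(2), the domain of the closure of $A^0_\hbar|_{\cD}$ therefore contains $\cF_{\delta|z|}$. By Proposition \ref{prop:decay}(1), so does its range. A strictly positive symmetric operator with dense range is essentially self-adjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:commute}]
Replace $A$ and $B$ by $1+A$ and $1+B$, which still commute formally. It suffices to show that the bounded self-adjoint operators $A_\hbar^{-1}$ and $B_\hbar^{-1}$ commute.

Let $\delta:=\min\{\delta_0(A),\delta_0(B)\}$. Suppose first that $b$ is so small that both parts of Proposition \ref{prop:decay} apply to both polynomials. Given $\varphi\in\cD$, put
\[
f:=A_\hbar^{-1}B_\hbar^{-1}\varphi\in\cF_{\delta|z|}.
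\]
By Proposition \ref{prop:domain}, $B^0_\hbar A^0_\hbar f=\varphi$. By \eqref{eq:entire},
\[
A^0_\hbar(B^0_\hbar f)=\varphi.
\]
The function $B^0_\hbar f$ lies in $\cF_{\delta|z|/2}$, and hence in the form domain of $A_\hbar$. The uniqueness statement of Proposition \ref{prop:domain} gives $B^0_\hbar f=A_\hbar^{-1}\varphi$. Since $f$ lies in the form domain of $B_\hbar$, the same statement gives $f=B_\hbar^{-1}A_\hbar^{-1}\varphi$.

As $\cD$ is dense, the commutator $[A_\hbar^{-1},B_\hbar^{-1}]$ vanishes for all small $\hbar>0$. It is real analytic on $(0,\infty)$ by Theorem \ref{thm:analytic}, so it vanishes for all $\hbar>0$.
\end{proof}

\section{Counting joint eigenvalues}

\topic{Setting.} Throughout this section $A_1,\dots,A_r$ are positive polynomials that commute formally in pairs, and $A:=\sum_iA_i$ is proper. The objects $h$ and $D(b)$ are those attached to $A$ in \S3.

\topic{Analytic branches.} Rellich's theorem is local. To apply it on all of $(0,\infty)$ we must show that no eigenvalue escapes to infinity at a finite value of $b$.

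\begin{lemma}\label{lem:escape}
Let $I\subseteq(0,\infty)$ be a compact interval. There is a constant $C$ such that every real analytic branch $\lambda(b)$ of eigenvalues of $A_\hbar$ satisfies
\[
|(\log\lambda)'(b)|\leq C\,(1+|\log\lambda(b)|)
\]
at every $b\in I$ where it is defined.
\end{lemma}

\begin{proof}
Let $f=f(b)$ be a real analytic unit eigenvector for $\lambda(b)$, and put $F:=D(b)^{-1}e^{-bh/2}f$. The derivative of $1/\lambda$ is the expectation at $f$ of the derivative of $A_\hbar^{-1}$. Differentiating the three factors of \eqref{eq:formula} gives
\[
\Big(\frac1\lambda\Big)'=-\frac1\lambda\int h|f|^2\,d\gamma-\langle D'(b)F,F\rangle.
\]
By Proposition \ref{prop:formula},
\[
\|F\|^2\leq C\langle D(b)F,F\rangle=C/\lambda.
\]
By Jensen's inequality and \eqref{eq:lower},
\[
0\leq b\int h|f|^2\,d\gamma\leq\log\int e^{bh}|f|^2\,d\gamma\leq\log(\lambda/\nu_b).
\]
The lemma follows on multiplying the first formula by $\lambda$.
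\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basis}]
By Theorem \ref{thm:analytic}, $A_\hbar^{-1}$ is a real analytic family of positive, injective, compact operators. So every eigenvalue of $A_\hbar$ lies on a local analytic branch. By Lemma \ref{lem:escape} and Gr\"onwall's inequality, a branch stays bounded as $b$ approaches any $b_1\in(0,\infty)$. Near $b_1$, a bounded part of the spectrum is covered by finitely many local branches. The given branch must agree with one of them, and therefore continues past $b_1$.

We obtain countably many distinct analytic branches on $(0,\infty)$. Their eigenprojections are analytic, mutually orthogonal, and of finite rank, and they add up to the identity for every $b$. Outside the countable set where two branches cross, they are spectral projections of $A_\hbar$. Since $A$ commutes formally with each $A_i$, Theorem \ref{thm:commute} shows that they commute with the operators $(1+(A_i)_\hbar)^{-1}$. By continuity this holds for all $b$.

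Choose an analytic orthonormal frame for each projection. In this frame the operators $(1+(A_i)_\hbar)^{-1}$ are commuting, analytic, positive definite Hermitian matrices. Split the space into the analytic eigenspaces of the first matrix, split each of these using the second matrix, and continue. The resulting frames form the required basis.
\end{proof}

\topic{Reduction to one operator.} Fix $\hbar>0$ and $\mathbf t\in(\R_{>0})^r$. In the rest of this section, constants may depend on $\hbar$, $\mathbf t$, and the $A_i$, but not on $L\geq1$. Consider the proper polynomial
\[
K:=\sum_{i=1}^re^{-t_iL}A_i.
\]
By Proposition \ref{prop:domain}, applied to $K$ and to each $1+A_i$, the closed form of $K_\hbar$ is $\sum_ie^{-t_iL}q_{A_i}$. Hence $f_j$ is an eigenvector of $K_\hbar$ with eigenvalue
\[
\lambda_j:=\sum_{i=1}^re^{-t_iL}E_{i,j}.
\]
Put $\mathcal N(s):=\#\{j\mid\lambda_j\leq s\}$. Since all the $E_{i,j}$ are positive,
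\begin{equation}\label{eq:sandwich}
\mathcal N(1)\leq\#\{j\mid E_{i,j}\leq e^{t_iL},\ \forall i\}\leq\mathcal N(r).
\end{equation}
We compare $\mathcal N$ with the smoothed count $\mathcal R(s):=\sum_j(1-\lambda_j/s)_+$. Term by term,
\begin{equation}\label{eq:riesz}
\mathcal R(s)\leq\mathcal N(s)\leq2\mathcal R(2s)-\mathcal R(s).
\end{equation}

\topic{Averaging over coherent states.} Write $K=\sum_vd_ve^v$ and put
\[
\sigma^\pm:=\sum_vd_ve^{\pm b^2|v|^2/2}e^{b\ell_v}.
\]
The following are the Berezin--Lieb inequalities in our setting; compare \cite{LST16}.

\begin{proposition}\label{prop:BL}
For every $s>0$,
\[
\pi^{-n}\int(1-\sigma^+/s)_+\,dz\leq\mathcal R(s)\leq\pi^{-n}\int(1-\sigma^-/s)_+\,dz.
\]
\end{proposition}

\begin{proof}
Let $k_z(w):=e^{w\cdot\bar z-|z|^2/2}$, a unit vector in $\cD$, and put
\[
p_j(z):=|\langle f_j,k_z\rangle|^2=|f_j(z)|^2e^{-|z|^2}.
\]
For fixed $j$, the measure $\pi^{-n}p_j\,dz$ has mass one. By Lemma \ref{lem:form} it gives $\sigma^-$ the mean $\lambda_j$. For fixed $z$ we have $\sum_jp_j(z)=1$ and
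\[
\sum_j\lambda_jp_j(z)=\langle K^0_\hbar k_z,k_z\rangle=\sigma^+(z).
\]
Apply Jensen's inequality to the convex function $\lambda\mapsto(1-\lambda/s)_+$ in both situations. Summing the first inequality over $j$ gives the upper bound. Integrating the second over $z$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
Identify $\C^n$ with $V^*$ as in \S2, and put
\[
\tau(\xi):=\max_i\big(A_i^{\mathrm{trop}}(\xi)-t_iL\big),\qquad W(y):=\vol\{\tau\leq y\}.
\]
Both $\sigma^+$ and $\sigma^-$ lie between $e^{\tau-C}$ and $e^{\tau+C}$.

Let $t_*:=\min_it_i$. By homogeneity, the set $\{\tau\leq y\}$ is contained in $(L+|y|/t_*)\Delta_{\mathbf t}$. It contains $(L-|y|/t_*)\Delta_{\mathbf t}$ whenever $L>|y|/t_*$. Therefore
\[
W(y)=\vol(\Delta_{\mathbf t})L^{2n}+O\big((1+|y|)^{2n}L^{2n-1}\big).
\]
For fixed $y$, Fubini's theorem now gives
\[
\int(1-e^{\tau-y})_+\,d\vol=\int_0^\infty W(y-x)e^{-x}\,dx=\vol(\Delta_{\mathbf t})L^{2n}+O(L^{2n-1}).
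\]
Use this with $y=\log s\pm C$ in Proposition \ref{prop:BL}. For every fixed $s>0$ we get
\[
\mathcal R(s)=\frac{\vol(\Delta_{\mathbf t})}{(2\pi\hbar)^n}L^{2n}+O(L^{2n-1}).
\]
The main term does not depend on $s$. By \eqref{eq:riesz}, the same estimate therefore holds for $\mathcal N(1)$ and $\mathcal N(r)$. The theorem follows from \eqref{eq:sandwich}.
\end{proof}

\section{The Goncharov--Kenyon Hamiltonians}

\topic{Setting.} We return to a minimal weighted bipartite graph $\Gamma$ on $\mathbf T$ and use the notation of \S2.

\topic{Properness.} The only hypothesis of our general theorems that still needs work is properness. We check it by the classical device of rounding a height function; compare \cite{Thu90}.

\begin{proposition}\label{prop:proper}
For every interior lattice point $a$ of $N$, the Hamiltonian $H_a$ is a proper positive polynomial.
\end{proposition}

\begin{proof}
Call a real $1$-chain $\psi$ a \textit{fractional matching of class $a$} if its coefficients are non-negative, they add up to $1$ at each vertex, and $[\psi-\theta]=a$.

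We first show that such a chain is a convex combination of perfect matchings of class $a$. The map $H_1(\Gamma;\Z)\to H_1(\mathbf T;\Z)$ is onto. Adding an integral cycle to a perfect matching therefore produces an integral chain $\zeta$ with all vertex sums equal to $1$ and $[\zeta-\theta]=a$. The cycle $\psi-\zeta$ is null-homologous on $\mathbf T$, so it equals $\partial\rho$ for a real function $\rho$ on the faces. For $s\in[0,1)$ put
\[
M_s:=\zeta+\partial\lfloor\rho+s\rfloor.
\]
The coefficient of $M_s$ on an edge $e$ is $\lfloor\psi_e\rfloor$ or $\lceil\psi_e\rceil$, and so is a non-negative integer. The vertex sums and the class of $M_s$ are those of $\zeta$. Thus $M_s$ is a perfect matching of class $a$. Since $\int_0^1\lfloor x+s\rfloor\,ds=x$, the average of $M_s$ over $s$ is $\psi$.

It remains to show that the images in $V$ of the cycles $\psi-\theta$ cover a neighborhood of $0$. As $a$ is an interior point, $a/(1-\epsilon)\in N$ for some $\epsilon\in(0,1)$. Write this point as a convex combination $\sum_is_i[M_i-\theta]$ of vertices of $N$, and put
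\[
\psi_0:=\epsilon\theta+(1-\epsilon)\sum_is_iM_i.
\]
By (D2), this is a fractional matching of class $a$ with strictly positive coefficients, and $\psi_0-\theta\in\ker\omega$. For every sufficiently small real function $\rho$ on the faces, $\psi_0+\partial\rho$ is again a fractional matching of class $a$. By (D1), the face boundaries and $\ker\omega$ together span $H_1(\Gamma;\R)$. Hence the images of these cycles $\partial\rho$ cover a neighborhood of $0$ in $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We recall from \cite{GK13} why the Hamiltonians commute formally. The map $(M_1,M_2)\mapsto(\widetilde M_1,\widetilde M_2)$ in (D3) is an involution. It preserves the class of each matching. It also preserves the chain $M_1+M_2$, and hence the product of the weights and the sum $v_{M_1}+v_{M_2}$. It reverses the sign of $\omega(v_{M_1},v_{M_2})$. This gives \eqref{eq:formal} for any two Hamiltonians.

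By Proposition \ref{prop:proper}, each $H_a$ is proper, and so is their sum. Part (1) now follows from Theorems \ref{thm:commute} and \ref{thm:analytic}, and part (2) from Theorem \ref{thm:basis}. Part (3) is Theorem \ref{thm:weyl} with $n=r=g$, and
\[
c(\Gamma,\hbar,\mathbf t)=\frac{\vol\{\xi\in V^*\mid H_i^{\mathrm{trop}}(\xi)\leq t_i,\ \forall i=1,\dots,g\}}{(2\pi\hbar)^g}.\qedhere
\]
\end{proof}

\topic{Mutations.} The proof of Theorem \ref{thm:mutation} uses the standard conjugation formula for the quantum dilogarithm, stated at the level of closed forms.

\begin{proof}[Proof of Theorem \ref{thm:mutation}]
Sort the exponents by the value of $\omega(u,\cdot)$. This gives
\[
A=B_0+B_1+(1+\kappa e^u)B_{-1},\qquad A'=B_0+(1+\kappa e^u)B_1+B_{-1},
\]
where the exponents $v$ of $B_j$ satisfy $\omega(u,v)=j$. Each $B_j$ is positive or zero, since $B_0$ and $B_1$ are subsums of $A$, and $B_{-1}$ is a subsum of $A'$. By Proposition \ref{prop:domain}, applied to $1+A$ and $1+A'$, it suffices to prove that $q_A(Uf)=q_{A'}(f)$ in $[0,\infty]$ for every $f\in\cF$.

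Put $x:=bZ(u)+\log\kappa$ and $p:=bZ(v)$. If $\omega(u,v)=0$, then $U=\Psi(x)$ commutes with $p$, and the corresponding term of the form is unchanged.

Suppose that $\omega(u,v)=1$. By the Stone--von Neumann theorem we may realize $x$ as the coordinate and $p$ as $-i\hbar\partial_x$ on vector valued functions on $\R$. By the Paley--Wiener theorem, the domain of $e^{p/2}$ is the Hardy space of the strip $-\hbar/2<\operatorname{Im}x<0$, and $e^{p/2}f(x)=f(x-i\hbar/2)$. Also
\[
e^{(p+x)/2}=e^{-ix^2/2\hbar}\,e^{p/2}\,e^{ix^2/2\hbar},\qquad|e^{i(s-i\eta)^2/2\hbar}|=e^{s\eta/\hbar}.
\]
By the first relation in \eqref{eq:dilog}, $\Psi f$ lies in the Hardy space if and only if both $f$ and $e^{ix^2/2\hbar}f$ do. The second relation then gives, in $[0,\infty]$,
\[
\|e^{p/2}Uf\|^2=\|e^{p/2}f\|^2+\|e^{(p+x)/2}f\|^2.
\]
Summing over the exponents of $B_1$ yields $q_{B_1}(Uf)=q_{(1+\kappa e^u)B_1}(f)$.

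If $\omega(u,v)=-1$, complex conjugation gives the same identity with $U^{-1}$ in place of $U$. Applied to $Uf$, it yields $q_{(1+\kappa e^u)B_{-1}}(Uf)=q_{B_{-1}}(f)$. Adding the three contributions proves that $A'_\hbar=U^{-1}A_\hbar U$.

Finally, a perfect matching uses at most two edges of a quadrilateral face. By (D4), the hypotheses therefore hold for all the Hamiltonians $H_a$ with the same $u$ and $\kappa$. A single unitary operator thus intertwines the two families of Hamiltonians.
\end{proof}

\end{document}
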